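\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\phi{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\PA}{\mathrm{PA}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\num}[1]{\underline{#1}}
\newcommand{\core}[1]{\langle #1\rangle}
\newcommand{\tab}{\mathrm{tab}}
\newcommand{\op}{\mathbin{\diamond}}

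\title{On Kreisel's Conjecture for Peano Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of steps is one of the basic measures of the complexity of a proof. Kreisel conjectured that Peano arithmetic proves $\forall x\,\phi(x)$ whenever it proves all numerical instances of $\phi$ in a bounded number of steps. This statement is very sensitive to the formalisation, and the known positive results change the language, the logic, or the induction schema. We prove the conjecture for the textbook system of Kleene, which has addition and multiplication as function symbols, the usual quantifier axioms, finitely many equality axioms, and successor induction for all formulas. More generally, we show that the tuples $\bar n$ for which $\phi(\bar n)$ has a proof with $k$ steps lie in a Presburger definable set on which $\phi$ provably holds. It follows that the multiplication table cannot be proved in a bounded number of steps.
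\end{abstract}

\textbf{keywords:} Kreisel's conjecture, proof theory, length of proofs, Peano arithmetic, unification

\section{Introduction}

A short proof about a very large number cannot inspect all of that number, so it ought to prove something more general. Kreisel's conjecture is the best known attempt to make this expectation precise. It says that, if there is a $k$ such that Peano arithmetic proves $\phi(S^n0)$ in at most $k$ steps for every $n$, then it proves $\forall x\,\phi(x)$. The conjecture is Problem~34 in Friedman's list of 1975~\cite{Friedman} and has motivated much of the work on the number of steps in proofs.

The difficulty is that a proof with few steps may contain huge terms. The constraints on these terms form a second-order unification problem, and such problems are undecidable in the presence of a binary function symbol~\cite{Goldfarb,KP}. Parikh~\cite{Parikh} proved the conjecture when addition and multiplication are relation symbols, and Miyatake~\cite{Miyatake} allowed addition as a function symbol. There are also positive results for finitely axiomatised theories~\cite{KP}, for the least number principle for existential formulas~\cite{BP}, and for calculi without the schema of universal instantiation~\cite{Farmer}. Closest to our work is that of Hrube\v{s}. He proved the conjecture for the full language with finitely many equality axioms, but with the least number principle in place of induction, and he showed that this system does not derive induction in a bounded number of steps~\cite{Hrubes09}. He also showed that the conjecture fails for Peano arithmetic with a symbol for subtraction~\cite{Hrubes07}. A proof of the conjecture was announced by Baaz in the 1980s, see~\cite{Krajicek}, but we know of no published proof for successor induction in the full language.

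In this paper we prove the conjecture for Kleene's formalisation~\cite{Kleene} of Peano arithmetic. Equality is given there by finitely many axioms, as it is in~\cite{Hrubes09}. We use this in an essential way: the variant in which all formulas $x=y\to t(x)=t(y)$ are axioms is not covered. Our proof is semantic. From a model in which $\phi(a)$ fails we build a structure in which infinitely many of the short proofs, read as a single proof, are sound, and in which their numerals have the value $a$. Equality is interpreted as equality of values, and a large term may distinguish two objects of the same value. To validate induction we need two things: every definable set must have an element of least value, and every object of positive value must behave like a successor.

Section~\ref{sec.prelim} fixes the notation. In Section~\ref{sec.model} we pass to a nonstandard proof in a model with an automorphism. In Section~\ref{sec.trees} we use this automorphism to define an algebra of trees in which the structure of a term fades away as its value decreases. Although this algebra is not definable in the model, we show in Section~\ref{sec.unif}, by a unification argument, that it defines no new sets of numbers. Section~\ref{sec.cells} assigns values to large terms in a way that preserves this property, and Section~\ref{sec.objects} constructs the objects and their predecessors. The main theorem and its corollaries follow in Section~\ref{sec.main}.

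\section{Preliminaries}\label{sec.prelim}

\subsection{Proofs}

The language of $\PA$ consists of $0,S,+,\cdot$ and $=$. We write $\num n$ for $S^n0$. The logic, see~\cite[\S19]{Kleene}, has finitely many propositional axiom schemata, modus ponens, the schemata $\forall x A\to A[x/t]$ and $A[x/t]\to\exists xA$ for $t$ free for $x$ in $A$, and the rules that infer $C\to\forall xA$ from $C\to A$ and $\exists xA\to C$ from $A\to C$ for $x$ not free in $C$. The non-logical axioms are all formulas
\[
A[x/0]\land\forall x\,(A\to A[x/Sx])\to A
\]
and a finite list of axioms for $=$, $S$, $+$ and $\cdot$. We take the latter to be universally closed, which changes the number of steps by at most a constant factor. The \emph{number of steps} of a proof is the number of its formulas. A \emph{Presburger formula} is a formula without multiplication. $\PA$ proves all true Presburger sentences.

\begin{example}[Richardson~\cite{Richardson}]\label{ex.add}
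The terms $S^n(Sx)$ and $S(S^nx)$ are identical. So $\num n+x=S^nx$ has a proof by induction whose number of steps does not depend on $n$. Hence all equations $\num n+\num m=\num{n+m}$ have proofs with a bounded number of steps.
\end{example}

The \emph{terms of a proof} are the two sides of its equations and the terms $t$ of its quantifier axioms. The \emph{skeleton} of a proof is obtained by replacing each of these terms by the set of its variables, and keeping the justification of every step. The following lemma goes back to~\cite{Parikh}.

\begin{lemma}\label{lem.skeleton}
For every $\phi(\bar x)$ and $k$ there is a finite set of skeletons such that every sentence $\phi(\num{\bar n})$ which has a proof with at most $k$ steps has a proof with one of these skeletons.
\end{lemma}
\begin{proof}
See the appendix.
\end{proof}

\subsection{Terms}

We write $\op$ for either of $+$ and $\cdot$. Every term has exactly one of the forms $S^i0$, $S^ix$, $S^i(s\op t)$. We thus regard a term as a binary tree. Its \emph{positions} are words over $\{1,2\}$, and the exponent $i$ is the \emph{height} at a position. A position is \emph{inner} if it has the third form. The \emph{depth} of a term is the greatest length of a position.

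The \emph{reduced form} of a term is its normal form under the rules $0\cdot t\to0$, $t\cdot0\to0$ and $0+0\to0$. For a set $Z$ of variables, $t^Z$ is the reduced form of the result of replacing the variables in $Z$ by $0$. Substituting a reduced term other than $0$ creates no redex. Therefore
\begin{equation}\label{eq.subst}
(s[x/t])^Z=
\begin{cases}
s^{Z\cup\{x\}}&\text{if }t^Z=0,\\
s^{Z\setminus\{x\}}[x/t^Z]&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{Models}

For $M\models\PA$ we write $\Z(M)$ and $\Q(M)$ for its integers and rationals. We call their elements \emph{scalars} and code tuples of scalars in $M$. Definability always allows parameters. A \emph{program} is an element of $M$ which, according to $M$, is an index of a total function computable from the halting problem. So a program may decide $\Sigma_1$ questions. Unless we say otherwise, ``finite'' means finite in the standard sense.

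\section{From short proofs to a nonstandard proof}\label{sec.model}

Fix $\phi(\bar x)$ and $k$. Let $X$ be the set of all tuples $\bar n$ such that $\phi(\num{\bar n})$ has a proof with at most $k$ steps. Fix a countable nonstandard $M_0\models\PA$ and a tuple $\bar a$ in $M_0$ that satisfies every Presburger formula which is true of all members of $X$. Our goal, which we reach in Proposition~\ref{prop.main}, is to show that $M_0\models\phi(\bar a)$.

Every Presburger formula true of $\bar a$ is true of some member of $X$. So there are $\bar n_0,\bar n_1,\ldots$ in $X$ such that every Presburger formula true of $\bar a$ is true of almost all $\bar n_j$. By Lemma~\ref{lem.skeleton} we may assume that the sentences $\phi(\num{\bar n_j})$ have proofs with the same skeleton. Each place for a term in this skeleton gives a sequence of terms, which we call a \emph{family}. Let $\calT$ be the finite set consisting of these families, the constant families $0$ and $Sx$ for the variables $x$ of the skeleton, the families of the numerals $\num{\bar n_j}$, and the families of terms which occur as these numerals are substituted into $\phi$ one at a time.

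After passing to a subsequence, for each $t\in\calT$ and each $Z$ the terms $t_j^Z$ have one of the forms $S^{\sigma_j}0$, $S^{\sigma_j}x$, $S^{\sigma_j}F_j$, where $F_j$ begins with $+$ or $\cdot$, and where the form and the variables do not depend on $j$. We call the sequences $\sigma$ \emph{shifts} and the sequences $F$ \emph{symbols}. We include the constant shift $1$, which we also write as $S$, and the constant symbols $x_1+x_2$ and $x_1\cdot x_2$. The arguments of a symbol are the variables occurring in it. We may assume that every shift is constant, or positive and strictly increasing. We assume the same of the least and of the greatest height of each variable in each symbol.

An \emph{expression} is a formal term built from $0$, variables, shifts and symbols. It denotes a family. Let $\calE$ be the finite set of the following expressions, for $s,t\in\calT$: the expression $t^Z$ in the form just described, the formal substitution $s^{Z\setminus\{x\}}[x/t^Z]$, and, if $t$ is constant, the term $t^Z$ spelled out with $S$, $+$ and $\cdot$. For a sequence $f$ we write $f^\circ$ for its first member. Fix $T,D\geq1$ in $\N$ such that, for all $e\in\calE$ and all symbols $e$, the term $e^\circ$ has heights at most $T$ and depth at most $D$.

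Let $\gamma_0<\gamma_1<\cdots$ be numbers such that $\gamma_j$ codes the $j$-th members of all these sequences and exceeds their sizes. We apply the construction of Ehrenfeucht and Mostowski~\cite{EM}. By Ramsey's theorem we may thin out the $\gamma_j$ for $j>0$ so that every formula with parameters in $M_0$ has the same truth value on all sufficiently late increasing tuples. Let $(c_i)_{i\in\Z}$ be a sequence in an elementary extension of $M_0$ whose increasing tuples have these truth values. Let $M$ be the Skolem hull of $M_0$ and the $c_i$. Then $M_0\prec M$, and $c_i\mapsto c_{i-2}$ induces an automorphism $\eps$ of $M$ over $M_0$. For a sequence $f$ as above, $f^\bullet$ is its member coded by $c_0$. Put
\[
R=c_{-2}^2,\qquad B=c_{-1},\qquad K=c_0^2,\qquad
H=\{i\in\Z(M)\mid |i|\leq lc_0\text{ for some }l\in\N\}.
\]
All heights in the terms $e^\bullet$ lie in $H$.

\begin{lemma}\label{lem.maps}
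\begin{enumerate}
\item $R$ is nonstandard, $3R<B\in H$, and $i<K/2$ for all $i\in H$.
\item $0\leq\eps(i)\leq i$ and $\eps(i)<R$ for all $i\geq0$ in $H$.
\item If $f$ is a shift, or the least or greatest height of a variable in a symbol, then $f^\circ\leq\eps(f^\bullet)$. If $f$ is not constant, then $f^\bullet>3B$.
\item There is an additive map $\lambda\colon H\to\Q(M)$ which vanishes on $[0,B]$ such that $\lambda(\sigma^\bullet)$ is an integer $\geq K$ for every non-constant shift $\sigma$, and $\bar n^\bullet+\lambda(\bar n^\bullet)=\bar a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f,g\colon\N\to\N$ be primitive recursive. The sequence $f(\gamma_j)$ is eventually constant or eventually strictly increasing. In the first case $f(c_i)$ is standard. In the second case it is nonstandard and $f(c_i)>g(c_{i-1})$, because $f(\gamma_{j'})>g(\gamma_j)$ for fixed $j$ and large $j'$. This gives (1), (3), and $\eps(i)\leq lc_{-2}<R$.

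For the rest of (2) write $i=f(c_{-m},\ldots,c_m)$ with $f$ definable in $M_0$. As $0\leq i\leq lc_0$, the values of $f$ on late tuples are standard. If $\eps(i)>i$, then $f(\gamma_j,\ldots,\gamma_{j+2m})>f(\gamma_{j+2},\ldots,\gamma_{j+2m+2})$ for almost all $j$, which is an infinite descent in $\N$.

For (4) consider the homogeneous linear equations over $\Z$ satisfied by the numbers $\sigma^\bullet$, where $\sigma$ ranges over the shifts. They follow from finitely many, and these hold of the $\sigma_j$ for almost all $j$. Let $\pi(\bar x,g)$ say that the equations have a solution $(z_\sigma)_\sigma$ in which the shift $1$ gets the value $1$, the shifts of the numerals get the values $\bar x$, and all non-constant shifts get values $\geq g$. For every $g\in\N$ this Presburger formula holds of almost all $\bar n_j$, and hence of $\bar a$. By overspill, $M_0\models\pi(\bar a,g)$ for a nonstandard $g\in M_0$. Take a corresponding solution in $M_0$. Then $\lambda(\sigma^\bullet)=z_\sigma-\sigma^\bullet$ defines an additive map on the group $L$ generated by the $\sigma^\bullet$. It has the required values because $g>2K$.

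Let $C=\{i\mid |i|\leq lB\text{ for some }l\in\N\}$. By the first paragraph $L\cap C=\Z$, and $\lambda$ vanishes there. So $\lambda$ extends by $0$ on $C$ to $L+C$, and from there to $H$, since $\Q(M)$ is divisible.
\end{proof}

\section{An algebra of trees}\label{sec.trees}

The map $\lambda$ corrects the value of a shift. The map $\eps$ compresses all heights into the short interval $[0,R)$. We let $i\in H$ act on pairs $p\in\Z(M)\times\Q(M)$ and triples $q\in\Z(M)\times\Q(M)\times\Z(M)$ by
\[
p+i=(p_1+i,\ p_2+\lambda(i)),\qquad q+i=(q_1+i,\ q_2+\lambda(i),\ q_3+\eps(i)).
\]

A \emph{leaf} is a pair $p$ with $p_1\geq0$ such that $p_2=0$ if $p_1\leq B$. A \emph{tree} is a leaf or has the form $(q,w,y)$, where $q$ is a triple, $w\in M$, and $y$ is a core. A \emph{core} is one of infinitely many \emph{names} or has the form $\op(\tau_1,\tau_2)$ for trees $\tau_1,\tau_2$. Trees may have nonstandard depth. Formally they are labelled sets of words coded in $M$, and they are compared position by position. The \emph{weight} of a leaf $p$ is $\min(p_1,2B)$, and that of $(q,w,y)$ is $\min(w+q_1,2B)$.

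\begin{definition}
A \emph{line} $x$ has a leaf $p$ as its \emph{base} and determines a tree $x[i]$ for each $i\geq0$ in $H$. There are two kinds.
\begin{enumerate}
\item An \emph{N-line} is $(p,p',j)$, where $p'$ is a pair, $j\in\Z(M)$, $p_1+j\geq2B$ and $p'_1+j\geq2B$. We put $x[i]=p+i$ if $i<j$, and $x[i]=p'+i$ otherwise. The \emph{plain line} of $p$ is $(p,p,2B)$.
\item A \emph{C-line} is $(m,q,y)$, where $m>B$, $q$ is a triple with $q_3\leq q_1$, and $y$ is a core. Its base is $p=(m+q_1,q_2)$, and we require $p_1>B$ if $m\geq2B$. It is \emph{active} at $i$ if $q_3+\eps(i)\geq0$. In this case $x[i]=(q+i,\min(m,2B),y)$. Otherwise $x[i]=p+i$.
\end{enumerate}
The line $x+i$ is $(p+i,p'+i,j-i)$ or $(m,q+i,y)$, respectively. Thus $(x+i)[i']=x[i+i']$.
\end{definition}

If a C-line is active at $i$, then $q_1+i\geq q_3+\eps(i)\geq0$. So for both kinds the weight of $x[i]$ is $\min(p_1+i,2B)$, and it exceeds $B$ if $x$ is active at $i$. In particular the weight is a definable function of $i$, even though activity need not be definable.

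A \emph{pattern} is a term in the sense of $M$ with finitely many variables and with heights in $H$. Given a pattern $P$ and lines $\bar x$, we define the tree $P(\bar x)$. The subterm $S^i0$ gives $(0,0)+i$ and $S^ix$ gives $x[i]$. Suppose that $P_1,P_2$ give trees $\tau_1,\tau_2$ of weights $w_1,w_2$. The \emph{inner weight} of $S^i(P_1\op P_2)$ is
\[
w=\max(w_1,\ w_2,\ \min(w_1\op w_2,2B)).
\]
If $w\leq B$, we call the position \emph{evaluated}, and it gives the leaf $(w,0)+i$. Otherwise it gives $((0,0,0)+i,\,w,\,\op(\tau_1,\tau_2))$. This definition is legitimate for nonstandard $P$: the weights are computed by recursion in $M$, and the tree is then specified position by position.

A position of $P$ is \emph{open} if no proper prefix of it is evaluated. The open positions are those positions of $P$ which survive in $P(\bar x)$. Weights do not decrease towards the root, so every position of weight $>B$ is open.

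For $P=S^i(P_1\op P_2)$ we write $\core P(\bar x)$ for the core $\op(P_1(\bar x),P_2(\bar x))$. Let $\calC$ be the closure of the set of names under these operations. From now on all cores are in $\calC$.

\begin{example}
Let $P=x+(Sx+(\cdots+S^{c_0}x))$ and $x=(m,(-e,0,-e),y)$. For $e=0$ the core $y$ is present at all occurrences of $x$ in $P$. For $e=R$ it is present at none, although $R$ is far smaller than the height $c_0$.
\end{example}

\begin{observation}\label{obs.occurs}
No core is a proper subcore of itself.
\end{observation}
\begin{proof}
By induction on the construction of $y$, every infinite branch definable in $M$ has a longest prefix which is a position of $y$. If $y$ occurred in itself at a non-empty position $\pi$, the branch $\pi\pi\pi\cdots$ would have no such prefix.
\end{proof}

\section{Unification and definability}\label{sec.unif}

Let $\calS$ be the two-sorted structure which consists of $M$, the set $\calC$, and the relations $y=\core P(\bar x)$ for all patterns $P$ with an inner root. Here a line is represented by its scalars and, if it is a C-line, by its core. We will show that $\calS$ induces no new structure on $M$. The method is that of Mal'cev's quantifier elimination for term algebras~\cite{Malcev}. The point to check is that only finitely many values of $\eps$ and $\lambda$ matter.

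A \emph{system} has finitely many line variables. Each has a kind, its own scalar variables, and, for kind C, a core variable. The system says that these are lines, and it imposes an arithmetical \emph{condition} on the scalars together with finitely many \emph{equations} $P(\bar x)=P'(\bar x)$, \emph{definitions} $y=\core P(\bar x)$, and \emph{identifications} $y=y'$. We always use an identification to eliminate $y$ from the rest of the system. A system is \emph{solved} if it has no equations, every core variable has at most one definition, the definitions are acyclic, and the condition implies that each C-line in a definition is active at a fixed position of that definition.

\begin{lemma}\label{lem.unif}
Every system is equivalent to a finite disjunction of solved systems whose conditions are obtained by adding $\Delta_1$ conjuncts.
\end{lemma}
\begin{proof}
Let $Q$ be a non-empty definable set of positions at which a C-line occurs in a pattern. The line is active throughout $Q$ iff $q_3+\eps(i)\geq0$ for the least height $i$ in $Q$. It is inactive throughout $Q$ iff $q_3+\eps(i)<0$ for the greatest one. If $Q$ does not depend on the scalars, these are $\Delta_1$ conditions with the parameter $\eps(i)$.

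We use lexicographic induction on the numbers of C-lines, definitions and equations. Two definitions of the same variable are contradictory if their patterns begin with different operations. Otherwise we replace one of them by two equations between the immediate subpatterns. Now consider an equation $P=P'$. Its \emph{frontier} consists of the common positions of $P$ and $P'$ which are not inner in both. If a C-line is active at a frontier position, then this position is open. So in a solution it is open on the other side too, and it carries the same tree there. We distinguish finitely many cases.

\textbf{An active line faces an inner position.}
If a C-line $x=(m,q,y)$ is active at some position which is inner on the other side, then it is active at a fixed such position of greatest height $i$. Let $S^{i'}P_0$ be the subpattern on the other side, where $P_0$ has height $0$ at the root, and let $\delta=i'-i$. We add the conditions that $q=(0,0,0)+\delta$ and that the inner weight of $P_0$ is $\min(m,2B)$, and we add the definition $y=\core{P_0}$. Now $x$ is active at a height $h$ iff $h+\delta\geq0$. So, throughout the system, we may replace $x$ by the plain line of its base at all heights $h<-\delta$. If $x$ still occurs in $P_0$, there is no solution by Observation~\ref{obs.occurs}. Otherwise we replace each remaining $S^hx$ by $S^{h+\delta}P_0$. This removes a C-line.

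In the remaining cases we require each C-line to be inactive wherever it faces an inner position, $0$, or an N-line.

\textbf{Two C-lines face each other.}
For each pair of C-lines $x=(m,q,y)$ and $x'=(m',q',y')$, with bases $p$ and $p'$, let $Q$ be the set of positions at which $P$ has some $S^ix$ and $P'$ has some $S^{i'}x'$. One case is that both lines are inactive throughout $Q$. Otherwise one of them is active at a fixed position where its height is greatest. Then both are active there, and we add
\[
y=y',\qquad \min(m,2B)=\min(m',2B),\qquad q'=q+\delta,
\]
where $\delta$ is the value of $i-i'$ at this position. Let $Q_\delta$ be the set of positions in $Q$ with $i-i'=\delta$. Outside $Q_\delta$ the active trees would differ, so we require both lines to be inactive there. On $Q_\delta$ the two lines are active at the same positions.

If $p'=p+\delta$, the trees therefore agree throughout $Q_\delta$. Suppose that $p'\neq p+\delta$. Then $p_1>B$ or $p'_1>B$: otherwise $m,m'<2B$, so $m=m'$ and $p'=p+\delta$. Hence in a solution all positions of $Q_\delta$ are open. The inactive trees differ, so we require both lines to be active throughout $Q_\delta$. In both subcases the trees agree on $Q_\delta$, and we call these positions \emph{settled}.

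\textbf{The remaining comparisons.}
All C-lines at unsettled frontier positions are now inactive. The equation holds iff the roots of the two subtrees agree at every unsettled common position which is open on both sides. For two inner positions that are not evaluated, this means equal heights, inner weights and operations. In every other case both subtrees must be leaves, say $p+i$ and $p'+i'$, and these must be equal. Here each of $p,p'$ is a pair belonging to a line or has the form $(w,0)$ with $w\leq B$. All of this is $\Delta_1$ in the scalars, except possibly for the equations $p_2-p'_2=\lambda(i'-i)$. If no line is involved, such an equation follows from equality of the first coordinates, since then $|i'-i|\leq B$.

If the present case has no solution, discard it. Otherwise fix one solution. At an unsettled frontier position with $\max(i,i')>B$, one side has weight $>B$. So this position is open on both sides, and $i'-i=p_1-p'_1$ in the fixed solution. It follows that, at all unsettled frontier positions, $i'-i$ is within distance $B$ of one of finitely many numbers. Since $\lambda$ vanishes on $[0,B]$, the value $\lambda(i'-i)$ can be read from a finite table. So the equation can be replaced by a $\Delta_1$ condition.

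Finally, suppose that no equations and no multiple definitions are left. For each C-line in each definition we distinguish two cases. Either it is active at a fixed position of greatest height, or it is inactive everywhere in this definition and we replace it there by a plain line. After that, cyclic definitions have no solution by Observation~\ref{obs.occurs}.
\end{proof}

A formula is \emph{basic} if it is obtained from a system by existential quantification of some variables.

\begin{proposition}\label{prop.definable}
Every relation on $M$ which is definable in $\calS$ is definable in $M$. If it is defined by a basic formula with a $\Sigma_1$ condition, then it is $\Sigma_1$.
\end{proposition}
\begin{proof}
Basic formulas are closed under conjunction. By Lemma~\ref{lem.unif}, a basic formula with free core variables $\bar z$ and free scalar variables $\bar r$ is a finite disjunction of formulas
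\begin{equation}\label{eq.solved}
\exists\bar y\,\exists\bar s\,\bigl(\chi_0(\bar s)\land\chi(\bar s,\bar r)\land\bar z=\bar Q(\bar y,\bar s)\bigr).
\end{equation}
Here $\bar Q$ is the unfolding of the definitions, $\bar y$ are the undefined core variables on which $\bar z$ depends, and $\chi_0$ says that the lines are lines and are active at the fixed positions. Under $\chi_0$ each $y$ occurs in $\bar z$ at a fixed position, so $\bar z$ determines $\bar y$. We make two observations.

(a) If a basic formula $\psi(\bar z,\bar z',\bar r)$ holds when $\bar z'$ are distinct names not occurring in $\bar z$, then it holds for all $\bar z'$. Moreover, $\forall\bar z'\psi$ is a finite disjunction of basic formulas. Indeed, a disjunct~\eqref{eq.solved} can hold at such names only if it makes $\bar z'$ distinct members of $\bar y$ on which $\bar z$ does not depend. Such a disjunct puts no constraint on $\bar z'$. In particular, a basic formula whose core arguments are distinct names is arithmetical, and it is $\Sigma_1$ if its condition is.

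(b) Let $\bar s$ and $\bar s'$ satisfy $\chi_0$. Then $\bar Q(\bar y,\bar s)=\bar Q(\bar y,\bar s')$ iff the same positions of the unfolded patterns survive on both sides, with the same labels. This does not depend on $\bar y$. So by (a) it is an arithmetical relation $E(\bar s,\bar s')$.

Let $\psi$ be the formula~\eqref{eq.solved} and let $\psi_0(\bar z)$ be the same formula without $\chi$. By (b), $\neg\psi$ is the disjunction of $\neg\psi_0$ and the formula~\eqref{eq.solved} with $\chi$ replaced by $\neg\exists\bar s'(\chi_0(\bar s')\land E(\bar s,\bar s')\land\chi(\bar s',\bar r))$. Hence every Boolean combination of basic formulas is a finite disjunction of formulas
\begin{equation}\label{eq.normal}
\psi(\bar z,\bar r)\land\bigwedge\nolimits_l\neg\psi_l(\bar z),
\end{equation}
where $\psi$ and the $\psi_l$ are basic and the $\psi_l$ have no free scalar variables. So these Boolean combinations are closed under quantification of scalars.

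Next we quantify a core variable $z_0$ in~\eqref{eq.normal}. We may assume that $\psi$ has the form~\eqref{eq.solved}. Let $\bar z'=\bar Q'(\bar y',\bar s)$ be the part that describes the other core variables, and let $\bar y''$ be the rest of $\bar y$. A core contains only finitely many names. So by (a), the formula $\exists\bar y''\bigwedge_l\neg\psi_l(\bar Q(\bar y,\bar s))$ is equivalent to $\bigwedge_l\neg\forall\bar y''\psi_l(\bar Q(\bar y,\bar s))$, and hence to a disjunction of formulas $\psi'(\bar y',\bar s)\land\bigwedge_l\neg\psi'_l(\bar y')$. Since $\bar z'$ determines $\bar y'$, each disjunct contributes
\[
\exists\bar y'\exists\bar s\,(\chi_0\land\chi\land\bar z'=\bar Q'\land\psi')\ \land\
\bigwedge\nolimits_l\neg\exists\bar y'\exists\bar s\,(\chi_0\land\bar z'=\bar Q'\land\psi'_l).
\]
Thus every formula is equivalent to a Boolean combination of basic formulas. A core parameter is given by finitely many definitions from names, so both claims follow from (a).
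\end{proof}

\section{Cells and their values}\label{sec.cells}

We now assign values to formal applications of symbols, which we call cells. The value of a cell will depend on two things only. The first is a core computed from the nonstandard terms $F^\bullet$. The second is the deep part of its formal structure, where depth is measured in the standard terms $F^\circ$. The first makes the values consistent and the second makes their computation local.

\begin{definition}\label{def.cell}
Let $*$ be a new marker. We define the following notions by simultaneous induction. Every cell has a \emph{guide} $(w,y)$ with $0\leq w\leq2B$ and $y\in\calC$.
\begin{enumerate}
\item A \emph{pre-object} consists of a line, possibly a cell $u$, and a \emph{mask} $\mu$. The mask assigns a subset of $\{u,*\}$ to each $i\in M$ and is constant from $T+2$ on. If the line is a C-line $(m,q,y)$, then $u$ is present and has the guide $(\min(m,2B),y)$, we have $u\in\mu(i)$ for all $i$, and $*\in\mu(i)$ whenever $q_3+i<0$.
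\item Let $F$ be a symbol and $\bar x$ be pre-objects. Suppose that the cell of each $x_l$, if present, is in $\mu_l(i)$ for some height $i$ of the $l$-th variable in $F^\circ$. Then $F(\bar x)$ is a \emph{cell}. Its guide consists of the inner weight of the root of $F^\bullet(\bar x)$ and the core $\core{F^\bullet}(\bar x)$.
\item A \emph{template} over some cells is built from these cells as in (1) and (2), but with distinct variables in place of the scalars. Its \emph{instances} are the cells obtained by giving values to these variables. Its \emph{depth} is the nesting depth of symbols.
\item A \emph{block} of level $\ell\in\N$ consists of finitely many new cells with arbitrary guides, called \emph{atoms} of level $\ell$, a finite list of templates, and a program for each of these templates. The templates are over the new atoms and over cells whose atoms all have levels $<\ell$.
\end{enumerate}
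\end{definition}

There are only finitely many templates of a given depth over finitely many cells. The cells of $\bar x$ are at \emph{distance} $1$ from $F(\bar x)$, and greater distances are defined by iteration.

The \emph{table} $\tab(z)$ of a cell or marker $z$ is a finite set of \emph{entries} $(\pi,z')$, where $\pi$ is a word. It contains the entry $(\emptyset,z)$. If $z=F(\bar x)$, the $l$-th variable occurs in $F^\circ$ at position $\pi$ with height $i$, and $z'\in\mu_l(i)$, then it also contains $(\pi\pi',z'')$ for all $(\pi',z'')\in\tab(z')$. By the requirement in (2), every cell from which $z$ is built appears in its table. The \emph{length} of an entry is that of its word.

\begin{definition}
An entry $(\pi,z)$ is \emph{essential} if its length exceeds $D$, or $z$ is an atom, or $z=*$. The \emph{key} of a cell consists of its guide and the essential entries of its table. Its \emph{rank} is the greatest length of an essential entry, or $-1$ if there is none. The \emph{key} of a pre-object $x$ consists of $x[0]$ and the essential entries of $\tab(z)$ for $z\in\mu(0)$.
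\end{definition}

All instances of a template have the same rank.

\begin{lemma}\label{lem.local}
\begin{enumerate}
\item Two cells have the same key iff they have the same guide and the same essential entries of length $\leq2D$. For the instances of two given templates this is a $\Sigma_1$ condition on the scalars.
\item Every cell with the same key as $u$ is an instance of a template of depth $\leq D+1$ over the cells in the essential entries of $u$ of length $\leq2D$. These cells are at distance $\leq2D$ from $u$.
\item The key of a cell $x\op x'$ determines $\op$ and the keys of $x$ and $x'$. If $x[0]$ is not a leaf, then the key of $x$ determines that of its cell, and this cell has rank $-1$ or a smaller rank than $x\op x'$. The same holds for $x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Passing from a cell to one of its arguments adds between $1$ and $D$ letters to the word of an entry. So every entry of length $>2D$ comes from the table of a cell in an entry whose length is in $(D,2D]$. Equality of two cells given by templates is a quantifier-free condition on the scalars. Equality of guides is $\Sigma_1$ by Proposition~\ref{prop.definable}. This gives (1).

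For (2), unfold the given cell along each chain of arguments until we meet an atom or the longest word belonging to this chain has length $>D$. This takes at most $D+1$ steps. Where it stops at a cell, it gives an essential entry of length $\leq2D$.

For (3), the core of $x\op x'$ is $\op(x[0],x'[0])$, and every essential entry $(\pi,z)$ of $x$ gives an essential entry $(1\pi,z)$ of $x\op x'$. If $x[0]$ is not a leaf, it contains the guide of the cell of $x$, and the entries of $x$ are those of its cell, possibly together with $(\emptyset,*)$.
\end{proof}

We want to assign a value $v(u)\in M$ to each cell $u$. For a pre-object $x$ we then put $v(x)=p_1+p_2$ if $x[0]$ is a leaf $p$, and $v(x)=v(u)+q_1+q_2$ if $x[0]=(q,w,y)$ and $u$ is the cell of $x$. The value of a cell $u$ with guide $(w,y)$ is to be given by the first applicable rule in the following list.
\begin{enumerate}
\item[(V1)] If $w<2B$, then $v(u)=w$.
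\item[(V2)] If some cell $x\op x'$ has the same key as $u$, and $v(x)\op v(x')$ is an integer $\geq2B$, then $v(u)$ is this integer.
\item[(V3)] Suppose that, among the blocks of the atoms in $\tab(u)$, there is exactly one of maximal level, and that an instance of one of its templates has the same key as $u$. Take the first such template, its program $f$, and the least tuple $\bar s$ giving such an instance. Then $v(u)=\max(2B,f(\bar s))$.
\item[(V4)] $v(u)=2B$.
\end{enumerate}

\begin{lemma}\label{lem.values}
There is a function $v$ which obeys these rules and depends only on keys, such that for every template some program computes the values of its instances from their scalars.
\end{lemma}
\begin{proof}
We begin with rank $-1$. By Lemma~\ref{lem.local}/(2) these cells are the instances of finitely many templates over the empty set, so they are coded in $M$. Consider a C-line which is an argument of a symbol $F$ within such a cell, and let $f$ be the least height of the corresponding variable. The marker $*$ is not in the table, so $q_3+f^\circ\geq0$. By Lemma~\ref{lem.maps}/(3) the line is active at all its occurrences in $F^\bullet$. Therefore the set of positions of the guide, and hence its depth, is a definable function of the code.

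We define $v$ by recursion in $M$ on this depth. Rule (V3) never applies. For (V2) we ask a $\Sigma_1$ question and take the cell $x\op x'$ with the least code. The values needed for $v(x)$ and $v(x')$ belong to cells of rank $-1$ whose cores are proper subcores. The result depends only on the key. By Lemma~\ref{lem.local}/(3), every other choice of $x\op x'$ gives the same result.

For ranks $\geq0$ we use ordinary induction. By Lemma~\ref{lem.local}/(3), rule (V2) is unambiguous and refers only to smaller ranks. The least tuple in (V3) exists by Lemma~\ref{lem.local}/(1). For a given template, the candidates in (V2) and (V3) are instances of finitely many templates. So a program can find them by $\Sigma_1$ questions and then call one of finitely many programs that are already available.
\end{proof}

We fix this $v$. Cells may be nested to any finite depth, so a quantifier over cells is not obviously expressible in $\calS$. We show that it is, by replacing the deep parts of a cell by atoms.

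\begin{definition}
Let $\rho\in\N$. A \emph{$\rho$-record} of a tuple $\bar u$ of cells lists the cells at distance $\leq\rho$ from $\bar u$ by numbers, without repetition, and says which are the $\bar u$. It gives their guides. For each cell at distance $<\rho$ it says that it is an atom, or it gives its symbol and its arguments. For each template of depth $\leq\rho$ over the listed cells it gives a program for the values of its instances.
\end{definition}

For fixed $\rho$ and a fixed length of $\bar u$, a record consists of one of finitely many discrete descriptions and a tuple of bounded length from $\calS$. So formulas of $\calS$ can quantify over candidates for records. By Lemma~\ref{lem.values} every tuple of cells has a $\rho$-record.

\begin{lemma}\label{lem.extension}
For every $\rho$ and every length of $\bar u$ there are $\rho'$ and a formula $\mathrm{Ext}$ of $\calS$ with the following properties, whenever $r'$ is a $\rho'$-record of $\bar u$.
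\begin{enumerate}
\item If $\mathrm{Ext}(r',r)$, then $r$ is a $\rho$-record of $\bar u,u$ for some cell $u$.
\item For every cell $u$ there is a $\rho$-record $r$ of $\bar u,u$ with $\mathrm{Ext}(r',r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_0$ bound the number of cells in a $\rho$-record of $\bar u,u$. Call the cells from which $\bar u$ is built, including $\bar u$, \emph{old}. We consider a block with at most $\rho_0$ \emph{new} atoms whose level exceeds those of all old atoms. We also consider an instance $u'$ of a template of depth $\leq\rho$ over the new atoms and the old cells at distance $\leq\rho_0$ from $\bar u$.

\textbf{Computing a record of $\bar u,u'$.}
To compute the value of a cell without new atoms we consult $r'$. For a cell with new atoms we follow (V1)--(V4), and the block in (V3) is the new one. A recursive call in (V2) decreases the greatest length of an entry with a new atom, or it removes all such entries. Initially this length is at most $2\rho D$. By Lemma~\ref{lem.local}/(2), each call adds at most $D+1$ to the depth of the template and at most $2D$ to the distance of the old cells involved.

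So there is a $\rho_1$, independent of $\bar u$ and of the block, such that all cells and all candidates for (V2) met in these computations are instances of \emph{short} templates. These are the templates of depth $\leq\rho_1$ over the new atoms and the old cells at distance $\leq\rho_1$ from $\bar u$. We let the list of the new block consist of all short templates.

Put $\rho'=2\rho_1+2D+1$. The guides of instances of short templates are definable in $\calS$ from $r'$, the scalars, and the guides of the new atoms. Their entries of length $\leq2D$ contain instances of short templates or old cells at distance $\leq\rho_1+2D$. To compare two of these we unfold an old cell at most $\rho_1$ more times. By Lemma~\ref{lem.local}/(1), equality of keys is therefore expressed by a formula which does not depend on $\bar u$. As the recursion has bounded depth, the same is true of the values. Let $\mathrm{Ext}(r',r)$ say that there are guides for the new atoms, programs for the short templates, and a description of $u'$, such that $r$ is a $\rho$-record of $\bar u,u'$ according to this computation. Every such choice is realised by a block, which proves (1).

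\textbf{Copying a given cell $u$.}
Let $Y$ be the set of cells at distance $\leq\rho$ from $\bar u,u$. Let $Y_0\subseteq Y$ be the least set which contains $\bar u$ and which, with every cell at distance $<\rho$ from $\bar u,u$, contains the cells of its arguments. Its members are at distance $\leq\rho_0$ from $\bar u$. We keep the cells of $Y_0$. A cell of $Y\setminus Y_0$ that is an atom or is at distance exactly $\rho$ is replaced by a new atom with the same guide. The other cells of $Y\setminus Y_0$ are rebuilt from the copies of their arguments. Let $u'$ be the copy of $u$.

Let $h$ be the substitution which sends each new atom to its original. It preserves guides and maps the copy of $Y$ isomorphically onto $Y$. Every essential entry of $h(z)$ comes from an essential entry of $z$, either directly or through the table of the original of an atom. So $h$ maps cells with equal keys to cells with equal keys. As the program of a short template we choose one that computes the values of its image under $h$. Such a program exists by Lemma~\ref{lem.values}.

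We claim that $v(z)=v(h(z))$ for every cell $z$ met in the computation above, and we use induction along the recursion. If $z$ has no new atom, then $h(z)=z$. Rule (V1) depends only on the guide. If (V2) applies to $z$ with $x\op x'$, then by the induction hypothesis it applies to $h(z)$ with $h(x)\op h(x')$ and gives the same value. Otherwise (V3) applies, since $z$ is an instance of a short template. It gives $v(h(z'))$ for some $z'$ with the same key as $z$, and this is $v(h(z))$. So $\bar u,u'$ and $\bar u,u$ have the same $\rho$-records, which proves (2).
\end{proof}

\section{Objects and their predecessors}\label{sec.objects}

\begin{definition}
An \emph{object} is a pre-object $x$, with base $p$ and mask $\mu$, such that:
\begin{enumerate}
\item[(O1)] $p_2=0$, or $p_2$ is an integer $\geq K$ and $p_1\geq2B$.
\item[(O2)] If the line is $(p,p',j)$, then $p=p'$, or else $p'_2\geq K$, $p_1+j\geq K$ and $p_1+p_2=p'_1+p'_2$.
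\item[(O3)] If the line is $(m,q,y)$ and the cell is $u$, then $m=v(u)$ and $q_3\geq-R$. Moreover, $q_2=0$ or $q_1-q_3\geq2B$.
\item[(O4)] $\mu(i)=\emptyset$ whenever $v(x)+i\leq T+1$.
\end{enumerate}
\end{definition}

For an object we have $v(x)=p_1+p_2\in M$, and the weight of $x[0]$ is $\min(v(x),2B)$. An object with a C-line has value $>B-R$. For $m\in M$, the plain line of $(m,0)$ with no cell and the empty mask is an object $\mathbf m$ of value $m$.

We let expressions act on objects. The constant $0$ denotes $\mathbf 0$. A shift $\sigma$ adds $\sigma^\bullet$ to the line, keeps the cell, and replaces the mask by $i\mapsto\mu(i+\sigma^\circ)$. To apply a symbol $F$ to $\bar x$, we first delete those cells of $\bar x$ which violate the requirement of Definition~\ref{def.cell}/(2). We then form the cell $u=F(\bar x)$, with guide $(w,y)$ say. The line of the result is the plain line of $(w,0)$ if $w\leq B$, and $(v(u),(0,0,0),y)$ otherwise. Its cell is $u$ and its mask is constantly $\{u\}$, with one exception: if $w\leq B$ and $\tab(u)$ has only one entry, the result is $\mathbf w$.

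\begin{lemma}\label{lem.operations}
These operations map objects to objects. We have $v(\sigma x)=v(x)+\sigma^\bullet+\lambda(\sigma^\bullet)$ and $v(x+x')=v(x)+v(x')$. If $v(x),v(x')>0$, then $v(x\cdot x')=v(x)\cdot v(x')$.
\end{lemma}
\begin{proof}
For shifts we use Lemma~\ref{lem.maps}. A constant shift has $\lambda(\sigma^\bullet)=0$ and $\eps(\sigma^\bullet)=\sigma^\bullet$. Any other shift has $\lambda(\sigma^\bullet)\geq K$ and $\sigma^\bullet-\eps(\sigma^\bullet)\geq2B$. This gives (O1)--(O3). Both $q_3$ and the value increase by at least $\sigma^\circ$, so the condition on $*$ and (O4) are preserved.

For a symbol only (O4) needs an argument, and only if $w\leq B$ and $\tab(u)$ has a second entry. Then $\mu_l(i)\neq\emptyset$ for some height $i$ of a variable in $F^\circ$, so $v(x_l)+i>T+1$. This variable occurs in $F^\bullet$ with a height $\geq i$, so $w>T+1$.

For $x+x'$, and for $x\cdot x'$ with positive factors, we have $w=\min(v(x)\op v(x'),2B)$. So the claim follows from (V1) or (V2).
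\end{proof}

We write $x\equiv x'$ if $x[i]=x'[i]$ for all $i\geq0$ in $H$ and $\mu(i)=\mu'(i)$ for all $i\leq T$.

\begin{lemma}\label{lem.identities}
Let $e,e'\in\calE$ denote the same family, and let $x_l\equiv x'_l$ for all $l$. Then $e(\bar x)$ and $e'(\bar x')$ have the same key, and hence the same value.
\end{lemma}
\begin{proof}
By induction on $e$ we have $e(\bar x)[i]=(S^ie^\bullet)(\bar x)$. This tree depends only on $e^\bullet$ and the trees $x_l[i']$.

A second induction on $e$ describes the entries contributed by the mask of $e(\bar x)$ at $i$. For every occurrence of a variable $x_l$ in $S^ie^\circ$, with position $\pi$ and height $i'$, they include the entries of the members of $\mu_l(i')$, prefixed by $\pi$. All other entries contain cells created by $e$, at inner positions of $e^\circ$. These are not essential, because $e^\circ$ has depth $\leq D$. For $i=0$ all the heights $i'$ are at most $T$. So the essential entries depend only on $e^\circ$ and on the masks up to $T$.
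\end{proof}

The next lemma is the reason for the definitions of lines and masks.

\begin{lemma}\label{lem.pred}
If $v(x)=1$, then $x\equiv S\mathbf 0$. If $v(x)\geq2$, then $x\equiv Sz$ for an object $z$.
\end{lemma}
\begin{proof}
An object of value $1$ has an N-line with base $(1,0)$. By (O2) we have $p=p'$ or $j\geq K-1$, so $x[i]=(1,0)+i$ for all $i$. By (O4) its mask is empty up to $T$.

Let $v(x)\geq2$. Suppose first that $x$ has a C-line $(m,q,y)$ with $q_3>-R$, and let $u$ be its cell. Let $z$ have the line $(m,q+(-1),y)$ and the same cell. Its mask is $\mu'(i+1)=\mu(i)$ for $i\leq T$ and $\{u,*\}$ elsewhere. Since $3R<B$, this is an object, and $Sz\equiv x$.

In the remaining cases $z$ has the cell of $x$, the mask $\mu'(i+1)=\mu(i)$ for $i\leq T$ and $\emptyset$ elsewhere, and an N-line which we now choose. If $x$ has a line $(p,p',j)$ with $p\neq p'$ and $0<j\leq K/2$, then $p_1\geq K/2$ and we take $(p+(-1),p'+(-1),j+1)$. In every other case we can replace the line of $x$ by a plain line without changing any $x[i]$:
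\begin{itemize}
\item A C-line with $q_3=-R$ is nowhere active, since $\eps(i)<R$. We use its base.
\item For an N-line with $p=p'$ or $j>K/2$ we use $p$.
\item For any other N-line we have $j\leq0$ and use $p'$. It satisfies (O1) as $p'_1\geq2B$.
\end{itemize}
So let $x$ have the plain line of $p$. If $p_2=0$, take the plain line of $(p_1-1,0)$. Otherwise $p_1\geq2B$ and $p_2\geq K$, and we take $((v(x)-1,0),\ p+(-1),\ 1)$.
\end{proof}

\section{Generalisation of short proofs}\label{sec.main}

We now read the proofs of the sentences $\phi(\num{\bar n_j})$ as a single proof whose terms are families. Let $\alpha$ assign objects to variables, and let $Z$ be the set of variables whose objects have value $0$. For $t\in\calT$ let $t(\alpha)$ be the object denoted by the expression $t^Z$ under $\alpha$. We say that $\alpha$ \emph{satisfies} $s=t$ if $v(s(\alpha))=v(t(\alpha))$. The connectives are classical, and quantifiers range over all objects.

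\begin{lemma}\label{lem.semantics}
\begin{enumerate}
\item Satisfaction depends only on the free variables. It does not change if an object $x$ is replaced by some $x'\equiv x$, or if an object of value $0$ is replaced by another one.
\item Let $t\in\calT$ be free for $x$ in $A$, and let the terms of $A$ and $A[x/t]$ be in $\calT$. Then $\alpha$ satisfies $A[x/t]$ iff $\alpha[x\mapsto t(\alpha)]$ satisfies $A$.
\item If all terms of $A$ are constant families, then $\alpha$ satisfies $A$ iff $A$ holds in $M$ of the values of $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case it suffices to consider terms. Part (1) follows from Lemma~\ref{lem.identities}. For (2), a reduced term other than $0$ contains $S$ or a variable, so on objects of positive value its tree has positive weight. Hence $v(t(\alpha))=0$ iff $t^Z=0$. Now apply~\eqref{eq.subst} and Lemma~\ref{lem.identities}. For (3), Lemma~\ref{lem.identities} allows us to spell out $t^Z$ with $S$, $+$ and $\cdot$. No factor in it has value $0$, so Lemma~\ref{lem.operations} applies. For the quantifiers we use that every element of $M$ is a value.
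\end{proof}

\begin{lemma}\label{lem.least}
Let $A$ be a formula with terms in $\calT$, and let $\alpha$ be an assignment. The set of values of the objects $z$ such that $\alpha[x\mapsto z]$ satisfies $A$ is definable in $M$.
\end{lemma}
\begin{proof}
Give each object without a cell an arbitrary dummy cell. We show by induction on $A$ that there is a $\rho\geq1$ such that satisfaction of $A$ is expressed by a formula of $\calS$ in the kinds, scalars and masks of the objects and an arbitrary $\rho$-record of their cells.

For an equation $\rho=1$ suffices. Indeed, $v(t(\alpha))$ is obtained by adding a constant to $0$, to the value of a variable, or to the value of an instance of a template of depth $1$. A $1$-record also tells us which scalars and masks make an object with a given cell. The connectives are clear. For a quantifier we quantify over the kind, the scalars and the mask, and we use Lemma~\ref{lem.extension} for the cell.

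One more application of Lemma~\ref{lem.extension} shows that the set in question is definable in $\calS$. By Proposition~\ref{prop.definable} it is definable in $M$.
\end{proof}

\begin{proposition}\label{prop.main}
$M_0\models\phi(\bar a)$.
\end{proposition}
\begin{proof}
We show that every assignment satisfies every formula of the proof. The propositional axioms and modus ponens are clear. The quantifier rules, the quantifier axioms and the finitely many non-logical axioms are sound by parts (1), (2) and (3) of Lemma~\ref{lem.semantics}, respectively.

Consider an induction axiom for $A$ and an assignment which satisfies its two premises. Suppose that $A$ fails for some object. By Lemma~\ref{lem.least} there is such an object $x$ of least value. We have $v(x)>0$ by the first premise and Lemma~\ref{lem.semantics}. By Lemma~\ref{lem.pred} we have $x\equiv Sz$, where $z=\mathbf 0$ or $v(z)>0$. In both cases $Sz$ is the object denoted by the successor term of the axiom when the induction variable is assigned $z$. As $v(z)=v(x)-1$, the formula $A$ holds of $z$. By the second premise and Lemma~\ref{lem.semantics} it holds of $Sz$, and hence of $x$. This is a contradiction.

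So the last formula of the proof is satisfied. By Lemmas~\ref{lem.maps}/(4) and~\ref{lem.operations}, its numerals denote objects with the values $\bar a$. By Lemma~\ref{lem.semantics} we get $M\models\phi(\bar a)$, and $M_0\prec M$.
\end{proof}

\begin{theorem}\label{thm.main}
For every formula $\phi(\bar x)$ and every $k$ there is a Presburger formula $\pi(\bar x)$ such that $\PA\vdash\forall\bar x\,(\pi(\bar x)\to\phi(\bar x))$, and $\pi(\bar n)$ is true whenever $\phi(\num{\bar n})$ has a proof in $\PA$ with at most $k$ steps.
\end{theorem}
\begin{proof}
Let $\Pi(\bar x)$ be the set of Presburger formulas true of all members of $X$. By Proposition~\ref{prop.main}, the theory $\PA+\Pi(\bar a)+\neg\phi(\bar a)$ has no countable nonstandard model, so it is inconsistent. By compactness, a finite conjunction from $\Pi$ will do.
\end{proof}

\begin{corollary}[Kreisel's conjecture]
If there is a $k$ such that $\PA$ proves $\phi(\num n)$ in at most $k$ steps for every $n$, then $\PA\vdash\forall x\,\phi(x)$.
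\end{corollary}
\begin{proof}
The Presburger sentence $\forall x\,\pi(x)$ is true and therefore provable.
\end{proof}

\begin{corollary}
For every $\phi(x)$ and $k$ there are $d,g\geq1$ such that, if $n\geq g$ and $\PA$ proves $\phi(\num n)$ in at most $k$ steps, then $\PA\vdash\forall x\,\phi(\num n+\num d\cdot x)$.
\end{corollary}
\begin{proof}
The set defined by $\pi$ has some period $d$ from some $g$ on. So $\forall x\,\pi(\num n+\num d\cdot x)$ is provably equivalent to a true Presburger sentence.
\end{proof}

The last corollary contrasts with Example~\ref{ex.add}.

\begin{corollary}
There is no $k$ such that $\PA$ proves all equations $\num n\cdot\num m=\num{nm}$ in at most $k$ steps.
\end{corollary}
\begin{proof}
Otherwise Theorem~\ref{thm.main}, applied to $x\cdot y=z$, would give a Presburger definition of multiplication. The set of squares would then be ultimately periodic.
\end{proof}

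\begin{question}
Does Theorem~\ref{thm.main} remain true if all formulas $x=y\to t(x)=t(y)$ are added as axioms?
\end{question}

\section{Conclusion}

We have proved Kreisel's conjecture for Peano arithmetic with both binary function symbols, successor induction, and finitely many equality axioms. With a bounded number of steps, a proof can use only Presburger properties of the numerals in its conclusion. Parikh obtained this picture for a language in which the terms of a proof can themselves be described by linear equations. In the full language no such description exists, and our argument does not try to solve the unification problem of a skeleton. It gives the large terms new values instead.

Two problems seem to us the most natural ones to study next. The first is the question above. In our structure a large term can tell apart two objects of equal value, and a proof for the system with the identity schema would have to do without this freedom. The second is effectivity. The formula $\pi$ is obtained by Ramsey's theorem and compactness, and we do not know whether it can be computed from $\phi$ and $k$.

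\begin{thebibliography}{99}
\bibitem{BP} M. Baaz and P. Pudl\'ak. Kreisel's conjecture for $L\exists_1$. In P. Clote and J. Kraj\'i\v{c}ek, editors, \emph{Arithmetic, Proof Theory, and Computational Complexity}, pages 30--60. Oxford University Press, 1993.
\bibitem{EM} A. Ehrenfeucht and A. Mostowski. Models of axiomatic theories admitting automorphisms. \emph{Fundamenta Mathematicae}, 43:50--68, 1956.
\bibitem{Farmer} W. M. Farmer. The Kreisel length-of-proof problem. \emph{Annals of Mathematics and Artificial Intelligence}, 6:27--55, 1992.
\bibitem{Friedman} H. Friedman. One hundred and two problems in mathematical logic. \emph{Journal of Symbolic Logic}, 40:113--129, 1975.
\bibitem{Goldfarb} W. D. Goldfarb. The undecidability of the second-order unification problem. \emph{Theoretical Computer Science}, 13:225--230, 1981.
\bibitem{Hrubes07} P. Hrube\v{s}. Theories very close to PA where Kreisel's Conjecture is false. \emph{Journal of Symbolic Logic}, 72(1):123--137, 2007.
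\bibitem{Hrubes09} P. Hrube\v{s}. Kreisel's Conjecture with minimality principle. \emph{Journal of Symbolic Logic}, 74(3):976--988, 2009.
\bibitem{Kleene} S. C. Kleene. \emph{Introduction to Metamathematics}. North-Holland, 1952.
\bibitem{Krajicek} J. Kraj\'i\v{c}ek. Generalizations of proofs. In \emph{Proceedings of the 5th Easter Conference on Model Theory}, 1987.
\bibitem{KP} J. Kraj\'i\v{c}ek and P. Pudl\'ak. The number of proof lines and the size of proofs in first order logic. \emph{Archive for Mathematical Logic}, 27:69--84, 1988.
\bibitem{Malcev} A. I. Mal'cev. Axiomatizable classes of locally free algebras of various types. In \emph{The Metamathematics of Algebraic Systems}. North-Holland, 1971.
\bibitem{Miyatake} T. Miyatake. On the length of proofs in formal systems. \emph{Tsukuba Journal of Mathematics}, 4:115--125, 1980.
\bibitem{Parikh} R. J. Parikh. Some results on the length of proofs. \emph{Transactions of the American Mathematical Society}, 177:29--36, 1973.
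\bibitem{Richardson} D. Richardson. Sets of theorems with short proofs. \emph{Journal of Symbolic Logic}, 39:235--242, 1974.
\end{thebibliography}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem.skeleton}]
The \emph{shape} of a formula is obtained by erasing the names of the quantified variables and replacing every equation by one fixed constant. Substitution does not change shapes. Take a proof of $\phi(\num{\bar n})$ with at most $k$ steps. Introduce an unknown shape for each step and for each schematic formula letter in its justification. The justifications give first-order equations between these unknowns. We add the equations which fix the shapes of the last formula and of the axioms from the finite list. Only finitely many systems of equations arise in this way.

The shapes in the given proof are an instance of the most general solution of its system. Replace by $0=0$ every subformula occurrence that stands at a variable of this solution. All occurrences of a schematic letter in one inference, including its substitution instances, are cut at the same places. No new free occurrences of variables appear, so all side conditions are preserved. The last formula and the axioms from the finite list do not change. We thus obtain a proof of $\phi(\num{\bar n})$ whose sequence of shapes belongs to a fixed finite set.

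In this proof the number of variables that occur bound is bounded in terms of $\phi$ and $k$. Take $0$ as the term of every vacuous quantifier axiom, and substitute $0$ for every variable that is never bound. Then rename those remaining variables which occur neither in $\phi$ nor in the finite list of axioms, so that all variables belong to a fixed finite set. The result is still a proof of $\phi(\num{\bar n})$, and only finitely many skeletons are possible for it.
\end{proof}

\end{document}
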